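# Tight Iteration Complexity of Mixed Packing–Covering Semidefinite Programs via Square-Root Averaging

Claude

*Autonomous unpublished manuscript*

## Abstract

Consider the problem of finding nonnegative weights that satisfy one semidefinite packing constraint and one $d\times d$ semidefinite covering constraint, up to a relative error $\varepsilon$. Examples include E-optimal design, two-sided spectral approximation, and $\ell_\infty$ regression. For linear constraints and for pure semidefinite packing, first-order methods need only polylogarithmically many iterations at constant $\varepsilon$. Whether this extends to semidefinite covering has been an open question.

In this work, we settle the question for algorithms that access the constraints through their linear maps and adjoints. We give a deterministic algorithm that takes $\tilde O(d^{1/3}/\varepsilon)$ iterations, with no dependence on the width. We prove that every deterministic algorithm needs $\Omega(d^{1/3})$ iterations, already for $\varepsilon=1/2$. Randomized algorithms need $\Omega(d^{1/9})$ iterations, so no algorithm in this model is polylogarithmic. The upper bound rests on a self-bounding property in the local geometry of the logarithmic barrier, resembling one developed by Tsai, Cheng, and Li for the logarithmic loss.

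## 1 Introduction

Let $P_1,\dots,P_n$ be nonzero $p\times p$ Hermitian positive semidefinite (PSD) matrices, and let $C_1,\dots,C_n$ be $d\times d$ Hermitian PSD matrices. Write $P(x)=\sum_ix_iP_i$ and $C(x)=\sum_ix_iC_i$. Consider the *mixed packing–covering semidefinite program* (SDP):

$$\text{find }x\ge0\text{ such that }P(x)\preceq I\text{ and }C(x)\succeq I.\tag{1}$$

A vector $x\ge0$ is an *$\varepsilon$-solution* if $P(x)\preceq(1+\varepsilon)I$ and $C(x)\succeq(1-\varepsilon)I$. An algorithm *solves* (1) if it returns an $\varepsilon$-solution or correctly reports that (1) is infeasible. The *width* is $\rho=\max_i\|C_i\|/\|P_i\|$.

First-order solvers for (1) form weighted sums of the constraint matrices, apply a matrix function, and take inner products with the result. We therefore use the following model. In one *iteration*, an algorithm submits $x\in\mathbb R^n$ and Hermitian matrices $Y,Z$, and receives

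$$P(x),\qquad C(x),\qquad(\langle P_i,Y\rangle)_{i\le n},\qquad(\langle C_i,Z\rangle)_{i\le n}.$$

Computation between iterations is unrestricted.

When all matrices are diagonal, $\mathrm{poly}(\log(npd),1/\varepsilon)$ iterations suffice [16, 26]. The same holds when $d=1$, the pure packing case [1, 10, 19]. The extension to (1) was posed as an open problem in [16, 19]. Jambulapati et al. [11] announced a bound of $\mathrm{poly}(\log(npd\rho),1/\varepsilon)$ iterations, but later reported an error in the proof. Their erratum expects that a bound linear in $n$ can be recovered, and calls the polylogarithmic bound an important open problem. In September 2026, Ovsiankin [18] still listed the matter as unresolved.

Semidefinite covering poses two challenges. First, the partial derivatives of a covering potential are not monotone, so increasing one variable can increase the demand for another. The failure of such monotonicity is the error in [11]. Second, these derivatives have no useful uniform bound, so a few iterations can dominate their average.

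**Contributions.** We determine the deterministic iteration complexity of (1) at constant accuracy, as a function of $d$ and up to logarithmic factors.

- Algorithm 2 solves (1) in $\tilde O(\min\{n,d\}^{1/3}/\varepsilon)$ iterations (Theorem 7). It is deterministic, its bound does not involve $\rho$, and it certifies infeasibility when it reports it.
- Every deterministic algorithm needs more than $d^{1/3}/24$ iterations for $\varepsilon=1/2$, even when $p=1$, $n=d^2$, and $\rho\le d$ (Theorem 8).
- On the same class, every randomized algorithm needs $\Omega(d^{1/9})$ iterations (Theorem 8). The question of [11] thus has a negative answer in this model, without any complexity assumption.

| Algorithms | Covering constraint | Iteration complexity | References |
|---|---|---|---|
| Packing solvers | $d=1$ | $\mathrm{poly}(1/\varepsilon)$ | [1, 10, 19] |
| Matrix multiplicative weights | general | $n\,\mathrm{poly}(\log\rho,1/\varepsilon)$, suggested without proof | Erratum of [11] |
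| **Algorithm 2** | general | $\min\{n,d\}^{1/3}/\varepsilon$ | **Theorem 7** |
| **Any deterministic algorithm** | general | $\Omega(d^{1/3})$ | **Theorem 8** |
| **Any randomized algorithm** | general | $\Omega(d^{1/9})$ | **Theorem 8** |

*Table 1: Iteration bounds for (1). Upper bounds omit factors polylogarithmic in $npd/\varepsilon$.*

**Technical Breakthroughs.** Tsai, Cheng, and Li [23], building on [24], handle the unbounded gradient of the logarithmic loss in two steps. They measure the gradient in the local geometry of $-\log\det$ and bound its squared size by the available decrease of the loss. They then use this self-bounding property, in place of a uniform bound, in an averaging argument.

Our argument has a similar shape, but uses a different inequality. Lemma 3 shows that the *square root* of the covering gradient is self-bounding. Its squared displacement in the geometry of $-\log\det$ is at most the decrease of the potential. Lemma 4 shows that square roots of gradients can be averaged to obtain a valid lower bound on the potential.

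These two facts explain the exponent. Up to logarithmic factors, in $J$ steps each coordinate has an excessive derivative only $O(1)$ times. By self-bounding, the relative excess of its square root at a typical step is about $\sqrt{d/J}$. Averaging reduces this to $\sqrt d/J^{3/2}$, which is small once $J\gg d^{1/3}$.

The lower bounds hide a chain of rank-one constraints among isotropic ones, so that each iteration reveals only one link.

**Notations.** We write $\langle X,Y\rangle=\operatorname{tr}(XY)$ for Hermitian matrices. The operator, Frobenius, and trace norms are $\|\cdot\|$, $\|\cdot\|_F$, and $\|\cdot\|_1$. The all-ones vector is $\mathbf 1$ and the standard basis vectors are $\mathbf e_i$. Vector inequalities are entrywise. For positive numbers, $\mathrm{KL}(u\|y)=u\log(u/y)-u+y$.

## 2 Related Work

Width-independent solvers originate with Luby and Nisan [15]. Our rule of multiplicatively increasing all favorable coordinates comes from their work and from Young [26]. For pure packing and covering linear programs, Diakonikolas and Kornowski [7] recently obtained $\tilde O(1/\varepsilon)$ iterations and a nearly matching lower bound. For covering SDPs, Elbassioni and Makino [8] give an algorithm whose iteration bound is at least linear in $d$. Interior-point methods form Newton systems from the individual constraint matrices and fall outside our model.

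The exponent $1/3$ first appeared in the maximum-flow algorithm of Christiano et al. [5]. It is also known for $\ell_\infty$ regression [9, 12], a special case of (1). Averaging flows, and charging badly congested rounds to a change in energy, are ideas from [5]. Our square roots play the role of those flows.

Our outer loop is a variant of the exponential method of multipliers [25]. Weighting a primal regularizer by the dual variable is Sherman's idea [20]. Boob, Sawlani, and Wang [4] used an entropic version, and Jambulapati and Tian [13] a matrix version.

The deterministic lower bound uses a resisting oracle [17]. The closest work is that of Kornowski and Shamir [14] on matrix games with two-sided matrix–vector queries. Our setting additionally requires the hidden objects to be nearly rank one and all constraints to remain PSD. The randomized lower bound hides a signal in Gaussian noise, as in [22].

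## 3 Applications

### 3.1 E-Optimal Design

Let $A_i\succeq0$ be the information matrix of experiment $i$. A design of total weight at most one whose information matrix has smallest eigenvalue at least $v$ is a solution of (1) with $P_i=1$ and $C_i=A_i/v$. Further resource constraints only enlarge $p$, which enters our iteration bound logarithmically.

### 3.2 Spectral Approximation

Given $A_i\succeq0$ and $B_1,B_2\succ0$, consider finding $x\ge0$ with $B_1\preceq\sum_ix_iA_i\preceq B_2$. This is (1) with $P_i=B_2^{-1/2}A_iB_2^{-1/2}$ and $C_i=B_1^{-1/2}A_iB_1^{-1/2}$.

### 3.3 $\ell_\infty$ Regression

Let $a_1,\dots,a_n$ span $\mathbb R^d$ and let $c\ne0$. By the minimax theorem, $\min_{\langle c,z\rangle=1}\max_i\langle a_i,z\rangle^2$ is the largest $v$ such that $\sum_ix_ia_ia_i^\top\succeq vcc^\top$ for some probability vector $x$. Add $(\varepsilon/n)\sum_ia_ia_i^\top$ to the right-hand side and allow total weight $1+\varepsilon$. The right-hand side is now positive definite, so rescaling gives an instance of (1) that tests $v$ up to a factor $1+O(\varepsilon)$.

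## 4 Characterizations of the Potential

This section introduces the potential and the properties that replace monotonicity and boundedness of its gradient. All proofs are deferred to Appendix B.

Rescale the variables so that $\operatorname{tr}P_i=1$. Put $r=\min\{n,d\}$ and $T=\lceil1/\varepsilon\rceil$. Let $\gamma$ be the smallest power of two with $\gamma\ge\gamma_0$ and $e^{\gamma/3}\ge\max\{n,p,d,T\}$. Here $\gamma_0$ is a sufficiently large absolute constant, and we freely use numerical inequalities that hold for all large $\gamma$. Set

$$\nu=e^{\gamma/3},\quad F=e^{4\gamma},\quad\delta=F^{-3},\quad q=4\gamma,\quad K=32\gamma,\quad\theta=\gamma^{-4},\quad\lambda=13\gamma^{-2}.$$

For $y\ge\delta$, define $\varphi(y)=\gamma\theta\,\mathrm{KL}(y\|\delta)$ and $h(y)=\gamma y+\varphi(y)$. On $[\delta,14\nu]$ we have $0\le\varphi'\le\lambda$, $\gamma\le h'\le2\gamma$, and $0\le\varphi(y)\le y\varphi'(y)$. Let

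$$\Psi(x)=\sum_i\varphi(x_i)P_i,\qquad H(x)=\gamma P(x)+\Psi(x).$$

Call a triple $(M,B,s)$ *admissible* if $\operatorname{tr}e^M\le\nu^2$, $B\succeq I/2$, and $0\le s\le\nu^2\mathbf 1$. Fix such a triple. For $x\ge\delta\mathbf 1$, define

$$X(x)=e^{M+H(x)}\oplus e^{H(x)-2\gamma I},\qquad S(x)=B+\tfrac14C(x),\qquad V(x)=S(x)^{-(q+1)/2}.$$

The potential is $f=A+G$, where

$$A(x)=\operatorname{tr}X(x),\qquad E(x)=\operatorname{tr}S(x)^{-q},\qquad G(x)=E(x)-\langle s,x\rangle.$$

The function $A$ is increasing, while $E$ and $G$ are nonincreasing. With $\hat P_i=P_i\oplus P_i$, we have $\nabla f=a-b$, where

$$c_i(x)=\langle\hat P_i,X(x)\rangle,\qquad a_i(x)=h'(x_i)c_i(x),\qquad b_i(x)=\gamma\langle C_i,V(x)^2\rangle+s_i.$$

Let $\mathcal K=\{x\ge\delta\mathbf 1:f(x)\le2F\}$ and $f^\star=\inf_{x\ge\delta\mathbf 1}f(x)$.

**Lemma 1.** *We have $f(\delta\mathbf 1)\le F$. Every $x\in\mathcal K$ satisfies $P(x)\preceq7I$, $x\le7\nu\mathbf 1$, $a(x)\le F^2\mathbf 1$, and $f(x)\ge-F$. In particular, $f^\star$ is attained in $\mathcal K$.*

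### 4.1 "Smoothness"

The potential is smooth under small multiplicative changes, however large the matrices $C_i$ are. Separable upper bounds of this kind are familiar from multiplicative algorithms for optimal design [21].

**Lemma 2.** *Let $x\in\mathcal K$ and $x_i'=(1+\alpha_i)x_i\ge\delta$, where $|\alpha_i|\le1/K$. Then*

$$A(x')\le A(x)+\sum_ix_ia_i(x)(\alpha_i+K\alpha_i^2),\qquad G(x')\le G(x)+\sum_ix_ib_i(x)(-\alpha_i+K\alpha_i^2).$$

Define the *gain* of coordinate $i$ at $x\in\mathcal K$ by

$$g_i(x)=\max_{\alpha\ge\delta/x_i-1}x_i\left[(b_i-a_i)\alpha-K(a_i+b_i)\alpha^2\right]\ge0.$$

The maximizer is $\alpha_i=\max\left\{\frac{b_i-a_i}{2K(a_i+b_i)},\frac{\delta}{x_i}-1\right\}$, and $|\alpha_i|\le1/(2K)$. Write $x^+$ for the resulting point. Lemma 2 gives

$$\sum_ig_i(x)\le f(x)-f(x^+)\le f(x)-f^\star.\tag{2}$$

Away from the boundary, the left-hand side is a squared dual local norm of $\nabla f(x)$. Thus (2) is the direct analogue of Lemma 4 of [23].

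### 4.2 "Self-Bounding"

The next property controls how far the gradient moves. Define

$$\sigma_i(x)=\tfrac14\langle C_i,S(x)^{-1}\rangle\ \text{ if }d\le n,\qquad\sigma_i(x)=1/x_i\ \text{ otherwise}.$$

This is the negative gradient of the logarithmic barrier $-\log\det S(x)$ or $-\sum_i\log x_i$. In both cases,

$$\sigma_i\text{ is nonincreasing in }x,\qquad\sum_ix_i\sigma_i(x)\le r,\qquad C_i\preceq4\sigma_i(x)S(x).\tag{3}$$

**Lemma 3.** *If $\delta\mathbf 1\le x\le x'$, then*

$$\|S(x)^{1/2}(V(x)-V(x'))\|_F^2\le E(x)-E(x'),\qquad\|X(x)^{1/2}-X(x')^{1/2}\|_F^2\le A(x')-A(x).$$

*Consequently, for every $i$,*

$$\left(\sqrt{b_i(x)}-\sqrt{b_i(x')}\right)^2\le q\,\sigma_i(x)\,\big(E(x)-E(x')\big).$$

Averaging tangent planes of $G$ gives a lower bound whose slope is the mean of the gradients. Lemma 4 replaces that mean by the squared mean of their square roots, which is much less sensitive to rare large values.

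**Lemma 4.** *Let $y\ge\delta\mathbf 1$, and let $y^j\ge y$ for all $j$ in a finite set. Write $\operatorname{avg}$ for the mean over this set, and put $\bar b_i=\big(\operatorname{avg}\sqrt{b_i(y^j)}\big)^2$. Then, for every $u\ge\delta\mathbf 1$,*

$$G(u)\ge\operatorname{avg}\left[G(y^j)+\langle b(y^j),y^j\rangle\right]-\langle\bar b,u\rangle-q\operatorname{avg}\left[E(y)-E(y^j)\right].$$

## 5 Algorithms and Convergence Guarantees

### 5.1 Algorithm

Set $\eta=\gamma^{-6}$, $R=\gamma^8$, and $J=\gamma^{20}\lceil r^{1/3}\rceil$. To *raise* a coordinate is to multiply it by $1+\eta$. In each step, all selected coordinates are raised simultaneously.

> **Algorithm 1: One stage of potential minimization**
>
> **Input:** A point $x\ge\delta\mathbf 1$ with $f(x)\le F$, and a target $\xi\in(0,F]$.
>
> 1. Set $z=x$ and $\mu=\xi/(rR)$.
> 2. *Block $0$.* Repeat $R$ times: raise every $z_i$ with $\mu\sigma_i(z)\ge a_i(z)$.
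> 3. *Blocks $j=1,\dots,J$.* Set $y^j=z$. Repeat $R$ times: raise every $z_i$ with $b_i(z)\ge(1+\theta)a_i(z)$.
> 4. Set $y^{J+1}=z$. Return the point of smallest potential among $x,(y^1)^+,\dots,(y^{J+1})^+$.

The procedure $\mathrm{Solve}(M,B,s)$ starts at $\delta\mathbf 1$ and runs $\gamma^9$ consecutive stages, with targets

$$\xi_k=\gamma^{-7}F\left(1-\gamma^{-7}/2\right)^k,\qquad k=0,\dots,\gamma^9-1.$$

> **Algorithm 2: Mixed packing–covering solver**
>
> Set $x^0=\delta\mathbf 1$, $s^0=0$, $M_0=0$, $Y_0=I$, and $S_0=I$. For $t=1,\dots,T$:
>
> 1. $x^t=\mathrm{Solve}\big(M_{t-1}-\gamma I-2\Psi(x^{t-1}),\ S_{t-1}-I/4,\ s^{t-1}\big)$.
> 2. $M_t=M_{t-1}+\gamma(P(x^t)-I)$ and $S_t=S_{t-1}+(C(x^t)-I)/4$.
> 3. $Y_t=e^{M_t+\Psi(x^t)-2\Psi(x^{t-1})}$, $W_t=e^{H(x^t)-2\gamma I}$, and $Z_t=S_t^{-q-1}$.
> 4. $s_i^t=\varphi'(x_i^t)\langle P_i,Y_t\rangle$ for every $i$.
> 5. If $\Phi_t:=\operatorname{tr}Y_t+\operatorname{tr}S_t^{-q}>\nu^2$, stop and report infeasibility.
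>
> If the loop finishes, return $\bar x=\frac1T\sum_{t=1}^Tx^t$.

### 5.2 Convergence Guarantee

Each stage either meets its target or starts near the minimum. This is where Lemmas 3 and 4 are used.

**Lemma 5.** *Algorithm 1 returns a point $x'$ with $f(x')\le f(x)$. Moreover, either $f(x')\le f(x)-\xi$ or $f(x)-f^\star\le\gamma^7\xi$.*

**Corollary 6.** *For an admissible triple, $\mathrm{Solve}$ returns $x\in\mathcal K$ with $\partial_if(x)\ge-\nu^{-2}$ and $x_i\partial_if(x)\le\nu^{-2}$ for every $i$.*

**Theorem 7.** *Algorithm 2 solves (1) in*

$$O\left(\min\{n,d\}^{1/3}\,\varepsilon^{-1}\log^{37}(2npd/\varepsilon)\right)$$

*iterations. If it reports infeasibility at time $k$, then the PSD matrices*

$$\hat Y=\gamma\sum_{t=1}^kY_t+\lambda Y_k+(\gamma+\lambda)\sum_{t=1}^kW_t+k\nu^{-2}I,\qquad\hat Z=\gamma\sum_{t=1}^kZ_t$$

*satisfy $\langle P_i,\hat Y\rangle\ge\langle C_i,\hat Z\rangle$ for all $i$ and $\operatorname{tr}\hat Y<\operatorname{tr}\hat Z$.*

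These matrices certify infeasibility, because a solution $x$ of (1) would give $\operatorname{tr}\hat Y\ge\langle P(x),\hat Y\rangle\ge\langle C(x),\hat Z\rangle\ge\operatorname{tr}\hat Z$.

### 5.3 Time Complexity Analysis

Evaluating $f$, $a$, $b$, and $\sigma$ at one point takes $O(1)$ iterations and $O(1)$ eigendecompositions. Algorithm 2 makes $O(T\gamma^9JR)=O(T\gamma^{37}r^{1/3})$ such evaluations, which gives the count in Theorem 7.

We work in exact arithmetic and, as in [23], charge $\tilde O(d^\omega)$ operations for a $d\times d$ eigendecomposition, where $\omega$ is the matrix multiplication exponent. If the input has $N$ nonzero entries, the total time is $\tilde O\big((N+p^\omega+d^\omega)r^{1/3}/\varepsilon\big)$. The parameters were chosen to keep the proofs short, and they are far too conservative for practical use.

## 6 Lower Bounds

**Theorem 8.** *Let $d$ be sufficiently large. Consider instances of (1) with $p=1$, $P_i=1$, $n=d^2$, and $\rho\le d$, and let $\varepsilon=1/2$.*

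1. *Every deterministic algorithm that solves all these instances needs more than $d^{1/3}/24$ iterations in the worst case.*
2. *Every randomized algorithm that solves each of them with probability at least $2/3$ needs $\Omega(d^{1/9})$ iterations in the worst case.*

Both parts use two instances that differ essentially in the last link of a chain. For an integer $L\ge1$, put

$$m=L+1,\qquad\beta=\frac1{100m^3},\qquad v_0=\mathbf e_1,\qquad\Sigma=\beta I+\frac{v_0v_0^\top}{m^2}.$$

**Lemma 9.** *Let $v_0,\dots,v_L\in\mathbb R^d$ be unit vectors with $|\langle v_k,v_l\rangle|\le1/(20m^2)$ for $k\ne l$. Put $w_k=v_k-v_{k+1}$ for $k<L$, and $w_L=v_L$. Let $i_0,\dots,i_L$ be distinct indices, let $\chi\in\{0,1\}$, and suppose that the real symmetric matrices $C_i$ satisfy*

$$\Big\|C_i-2\beta I-\sum_{k<L+\chi:\ i_k=i}w_kw_k^\top\Big\|\le\beta\quad\text{for all }i.\tag{4}$$

*Then $P_i=1$ and the matrices $\Sigma^{-1/2}C_i\Sigma^{-1/2}$ form an instance of width at most $500m^3$. It is feasible if $\chi=1$, and it has no $1/2$-solution if $\chi=0$.*

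Theorems 7 and 8 together give the following.

**Corollary 10.** *Fix $\varepsilon\in(0,1/2]$ and $c\ge2$. On instances with $n,p\le d^c$, the deterministic iteration complexity of (1) is $\tilde\Theta(d^{1/3})$.*

## 7 Concluding Remarks

Semidefinite covering is polynomially harder for first-order methods than semidefinite packing, and the deterministic exponent is $1/3$. Several questions remain. The randomized exponent lies between $1/9$ and $1/3$. We have not determined the optimal joint dependence on $d$ and $\varepsilon$, or whether $n^{1/3}$ is optimal when $n\ll d$. Finally, our lower bounds do not apply to algorithms that access the constraint matrices in other ways.

## A Preliminaries

We use the following standard facts.

**(A1)** If a scalar function $g$ is convex or monotone, then so is $X\mapsto\operatorname{tr}g(X)$. For Hermitian $X,Y$, the Golden–Thompson inequality states that $\operatorname{tr}e^{X+Y}\le\operatorname{tr}(e^Xe^Y)$. See [3].

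**(A2)** For $X,Y\succeq0$ and $k>0$, we have $\operatorname{tr}(X^{1/2}YX^{1/2})^{2k}\le\operatorname{tr}(XY^2X)^k$ [2].

**(A3)** For $Q_i\succeq0$, $\alpha_i\in\mathbb R$, and $t_i>0$,

$$\Big(\sum_i\alpha_iQ_i\Big)^2\preceq\Big\|\sum_it_iQ_i\Big\|\sum_i\frac{\alpha_i^2}{t_i}Q_i.$$

If $\sum_iQ_i=I$, then also $(\sum_iQ_i/t_i)^{-1}\preceq\sum_it_iQ_i$. Both follow by taking Schur complements in $\sum_i\begin{pmatrix}\alpha_i^2/t_i&\alpha_i\\\alpha_i&t_i\end{pmatrix}\otimes Q_i\succeq0$.

**(A4)** For $Y,Y'\succ0$,

$$D(Y\|Y'):=\langle Y,\log Y-\log Y'\rangle-\operatorname{tr}Y+\operatorname{tr}Y'\ge\|Y^{1/2}-Y'^{1/2}\|_F^2.$$

Expanding in the two eigenbases reduces this to $\mathrm{KL}(u\|y)\ge(\sqrt u-\sqrt y)^2$. Taylor's theorem also gives $\mathrm{KL}(u\|y)\ge(u-y)^2/(2\max\{u,y\})$.

**(A5)** Every finite-dimensional normed space has an *Auerbach basis*, that is, a basis of unit vectors whose coordinate functionals have norm one. By the Hahn–Banach theorem, a linear functional on a subspace extends to the whole space with the same norm.

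**(A6)** Let $\mathbb S^d$ be the space of real symmetric matrices with the Frobenius inner product. A standard Gaussian element of $\mathbb S^d$ has operator norm at most $3\sqrt d$ with probability at least $1-2e^{-d/2}$ [6].

## B Proofs

### B.1 Proof of Lemma 1

We have $H(\delta\mathbf 1)\preceq\gamma\delta nI\preceq I$. Hence $f(\delta\mathbf 1)\le e\nu^2+e\nu+\nu2^q\le F$.

Let $x\in\mathcal K$ and $t=\|H(x)\|$. Since $\sum_ix_i=\operatorname{tr}P(x)\le\nu t/\gamma$, we have $\langle s,x\rangle\le e^\gamma t$. Therefore

$$e^{t-2\gamma}\le A(x)\le2F+e^\gamma t,$$

which forces $t\le7\gamma$. This gives $P(x)\preceq7I$, $x_i\le7\nu$, and $\langle s,x\rangle\le F$. It follows that $f(x)\ge-F$, $A(x)\le3F$, and $a_i(x)\le6\gamma F\le F^2$. Finally, $\mathcal K$ is nonempty and compact. ∎

### B.2 Proof of Lemma 2

Let $\Delta=\sum_i(h(x_i')-h(x_i))\hat P_i$. Since $|h(x_i')-h(x_i)|\le2\gamma x_i|\alpha_i|$, Lemma 1 and (A3) give

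$$\|\Delta\|\le14\gamma/K\le1,\qquad\Delta^2\preceq28\gamma^2\sum_ix_i\alpha_i^2\hat P_i.$$

By (A1) and $e^\Delta\preceq I+\Delta+\Delta^2$, we have $A(x')\le A(x)+\langle X(x),\Delta+\Delta^2\rangle$. Moreover, $h(x_i')-h(x_i)\le h'(x_i)x_i\alpha_i+\gamma\theta x_i\alpha_i^2$ and $\gamma c_i\le a_i$. The first claim follows because $28\gamma+\theta\le K$.

For the second claim, write $S=S(x)$ and put

$$Q_0=S^{-1/2}BS^{-1/2},\qquad Q_i=\tfrac14x_iS^{-1/2}C_iS^{-1/2},\qquad t_0=1,\qquad t_i=x_i/x_i'.$$

Then $\sum_{i\ge0}Q_i=I$. For $k=1,2,4,\dots,q$, define

$$\Lambda_k=\sum_{i\ge0}t_i^kQ_i,\qquad\pi_k=\operatorname{tr}\big(S^{-k/2}\Lambda_kS^{-k/2}\big)^{q/k}.$$

By (A3), $S(x')^{-1}\preceq S^{-1/2}\Lambda_1S^{-1/2}$ and $\Lambda_k^2\preceq\Lambda_{2k}$. The first relation gives $E(x')\le\pi_1$. The second, together with (A2), gives $\pi_k\le\pi_{2k}$. Hence

$$E(x')\le\pi_q=E(x)+\frac1q\sum_{i\ge1}x_i(b_i-s_i)\big((1+\alpha_i)^{-q}-1\big).$$

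For $|\alpha|\le1/K=1/(8q)$, we have $(1+\alpha)^{-q}\le1-q\alpha+q^2\alpha^2$. Subtracting $\langle s,x'\rangle$ finishes the proof. ∎

### B.3 Proof of Lemma 3

Use primes for quantities at $x'$. Let $v$ be a unit eigenvector of $S'$ with eigenvalue $t$. Since $S\preceq S'$, Jensen's inequality gives

$$v^*S^{-(q-1)/2}v\ge(v^*Sv)^{-(q-1)/2}\ge t^{-(q-1)/2}.$$

Multiplying by $t^{-(q+1)/2}$ and summing over an eigenbasis of $S'$ yields

$$\langle S^{-(q-1)/2},V'\rangle\ge E'.\tag{5}$$

Also $\langle S,V'^2\rangle\le\langle S',V'^2\rangle=E'$. Therefore

$$\|S^{1/2}(V-V')\|_F^2=E-2\langle S^{-(q-1)/2},V'\rangle+\langle S,V'^2\rangle\le E-E'.$$

Similarly, $\log X\preceq\log X'$, and Jensen's inequality in an eigenbasis of $X$ gives $\langle X^{1/2},X'^{1/2}\rangle\ge A$. This proves the second claim.

Finally, $\sqrt{b_i}$ is the Euclidean norm of the pair $(\sqrt\gamma\,C_i^{1/2}V,\sqrt{s_i})$. By the triangle inequality and (3),

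$$\left(\sqrt{b_i}-\sqrt{b_i'}\right)^2\le\gamma\|C_i^{1/2}(V-V')\|_F^2\le q\sigma_i\|S^{1/2}(V-V')\|_F^2.\qquad∎$$

### B.4 Proof of Lemma 4

Let $U=S(y)^{-(q-1)/2}$ and $\bar V=\operatorname{avg}V(y^j)$. The tangent inequality for $X\mapsto\operatorname{tr}X^q$ at $S(y)^{-1}$ gives

$$E(u)\ge q\langle U^2,S(u)^{-1}\rangle-(q-1)E(y).$$

Expanding $\|S(u)^{-1/2}U-S(u)^{1/2}\bar V\|_F^2\ge0$ gives

$$\langle U^2,S(u)^{-1}\rangle\ge2\langle U,\bar V\rangle-\langle B,\bar V^2\rangle-\tfrac14\langle C(u),\bar V^2\rangle.$$

We bound the three terms in turn. By (5), $\langle U,\bar V\rangle\ge\operatorname{avg}E(y^j)$. By convexity of $V\mapsto\|B^{1/2}V\|_F^2$,

$$\langle B,\bar V^2\rangle\le\operatorname{avg}\langle B,V(y^j)^2\rangle=\operatorname{avg}\left[E(y^j)-\langle b(y^j)-s,y^j\rangle/q\right].$$

The triangle inequality for the pairs in Appendix B.3 gives $\gamma\langle C_i,\bar V^2\rangle+s_i\le\bar b_i$. Combining these estimates,

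$$E(u)\ge\operatorname{avg}\left[E(y^j)+\langle b(y^j)-s,y^j\rangle\right]-\langle\bar b-s,u\rangle-(q-1)\operatorname{avg}\left[E(y)-E(y^j)\right].$$

Subtract $\langle s,u\rangle$ and use $E(y)\ge E(y^j)$. ∎

### B.5 Proof of Lemma 5

**Step 1: The effect of raising.** Consider a step taken at $z\in\mathcal K$. In block $0$, Lemma 2 and (3) show that $A$ increases by at most $2\eta\mu r\le\xi/R$, while $G$ does not increase.

In a later block, let $\alpha$ be the sum of $z_ia_i(z)$ over the raised coordinates. By Lemma 2, $A$ increases by at most $\eta(1+K\eta)\alpha$, and $G$ decreases by at least $\eta(1-K\eta)(1+\theta)\alpha$. Since $K\eta=32\theta/\gamma$, the increase of $A$ is at most $1-\theta/2$ times the decrease of $G$. Thus $f$ does not increase. Moreover, the increase of $A$ and the decrease of $E$ are each at most $2/\theta$ times the decrease of $f$.

By induction, every visited point satisfies $f(z)\le f(x)+\xi$ and lies in $\mathcal K$. Since $(1+\eta)^R\delta>7\nu$, Lemma 1 shows that

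$$\text{each coordinate is raised fewer than }R\text{ times in the whole stage.}\tag{6}$$

Clearly $f(x')\le f(x)$. Assume from now on that $f(x')>f(x)-\xi$. Then, for every $j\le J+1$,

$$f(x)-\xi<f((y^j)^+)\le f(y^j)\le f(x)+\xi.$$

With $\Gamma=5\xi/\theta$, the estimates above and (2) give

$$\sum_ig_i(y^j)\le2\xi,\qquad E(y^1)-E(y^{J+1})\le\Gamma,\qquad A(y^{J+1})-A(x)\le\Gamma.\tag{7}$$

**Step 2: A lower bound on $f^\star$.** Let $Q$ be the set of $j\in\{1,\dots,J\}$ with $E(y^j)-E(y^{j+1})\le2\Gamma/J$. By (7), $|Q|\ge J/2$. Write $\operatorname{avg}$ for the mean over $j\in Q$. Inside an average, $a_i$ and $b_i$ are evaluated at $y^j$.

Let $u\in\mathcal K$ minimize $f$. For $y\in\mathcal K$, convexity of the trace exponential gives

$$A(u)\ge A(y)+\sum_ic_i(y)\big(h(u_i)-h(y_i)\big)\ge A(y)+\sum_ia_i(y)\left[u_i-y_i+\tfrac\theta2\mathrm{KL}(u_i\|y_i)\right].$$

Average this over the points $y^j$ and add Lemma 4 with base point $y^1$. We obtain

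$$f(x)-\xi-f^\star\le q\Gamma+\sum_i\mathcal T_i,\tag{8}$$

where

$$\mathcal T_i=\bar b_iu_i-\operatorname{avg}\left[b_iy_i^j+a_i(u_i-y_i^j)+\tfrac\theta2a_i\mathrm{KL}(u_i\|y_i^j)\right].$$

**Step 3: Stability of the packing gradient.** Put $c_i^0=c_i(x)$ and $w=u+e^9y^{J+1}$, so that $\|P(w)\|=O(1)$. For a visited point $z$, let

$$\omega_i(z)=\big\langle\hat P_i,(X(z)^{1/2}-X(x)^{1/2})^2\big\rangle.$$

The triangle inequality gives $\big|\sqrt{c_i(z)}-\sqrt{c_i^0}\big|\le\sqrt{\omega_i(z)}$. Hence

$$\gamma\big(c_i^0/2-\omega_i(z)\big)\le a_i(z)\le4\gamma\big(c_i^0+\omega_i(z)\big).\tag{9}$$

Let $\bar\omega_i$ be the sum of three means of $\omega_i$: over the $R$ points at which the steps of block $0$ are taken, over the $JR$ points at which the later steps are taken, and over the points $y^j$ with $j\in Q$. By Lemma 3 and (7),

$$\sum_iw_i\bar\omega_i\le3\|P(w)\|\Gamma=O(\Gamma).\tag{10}$$

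**Step 4: The contribution of large derivatives.** Fix $i$. Let $Q_i$ be the set of $j\in Q$ with $b_i(y^j)\ge(1+\theta)a_i(y^j)$. By (6), $|Q_i|<R$. Put

$$b_i'=\min\{b_i,(1+\theta)a_i\},\qquad m_i=\frac1{|Q|}\sum_{j\in Q_i}\sqrt{b_i(y^j)}.$$

Then $\sqrt{\bar b_i}\le\operatorname{avg}\sqrt{b_i'}+m_i$, so

$$\bar b_i\le(1+\theta)\operatorname{avg}b_i'+(1+1/\theta)m_i^2\le\operatorname{avg}b_i'+2\theta\operatorname{avg}a_i+2m_i^2/\theta.\tag{11}$$

By (6), every block contains a step at which $i$ is not raised. Applying (3) and (9) at such a step of block $0$ gives, for all $j$,

$$\sigma_i(y^j)\le4\gamma rR\,(c_i^0+R\bar\omega_i)/\xi.$$

For $j\in Q_i$, let $z^j$ be the point at such a step of block $j$. Then $b_i(z^j)\le2a_i(z^j)$ and $y^j\le z^j\le y^{j+1}$. Lemma 3 and (9) give

$$b_i(y^j)\le2b_i(z^j)+\frac{4q\Gamma\sigma_i(y^j)}J\le16\gamma\big(c_i^0+\omega_i(z^j)\big)+\frac{320\gamma^2rR}{\theta J}(c_i^0+R\bar\omega_i).$$

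Now use the Cauchy–Schwarz inequality and $\sum_{j\in Q_i}\omega_i(z^j)\le JR\bar\omega_i$:

$$m_i^2\le\frac{4R}{J^2}\left[16\gamma Rc_i^0+16\gamma JR\bar\omega_i+\frac{320\gamma^2rR^2}{\theta J}(c_i^0+R\bar\omega_i)\right].$$

The parameter $r$ appears only through $r/J^3$. Substituting the values of $\theta$, $R$, and $J$ yields

$$2m_i^2/\theta\le\tfrac12\gamma\theta c_i^0+129\gamma\bar\omega_i.\tag{12}$$

**Step 5: Bounding $\sum_i\mathcal T_i$.** We divide the coordinates into three classes.

*(a) Coordinates with $u_i>e^9y_i^{J+1}$.* Here $\mathrm{KL}(u_i\|y_i^j)\ge8u_i$, and

$$b_iy_i^j+a_i(u_i-y_i^j)\ge b_i'u_i-(b_i'-a_i)(u_i-y_i^j)\ge(b_i'-\theta a_i)u_i.$$

By (11), followed by (9) and (12),

$$\mathcal T_i\le u_i\left(2m_i^2/\theta-\theta\operatorname{avg}a_i\right)\le130\gamma w_i\bar\omega_i.$$

By (10), this class contributes $O(\gamma\Gamma)$.

*(b) Coordinates with $u_i\le e^9y_i^{J+1}$ and $y_i^{J+1}>2y_i^1$.* Dropping nonpositive terms and using (9), (11), and (12),

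$$\mathcal T_i\le w_i(\bar b_i+\operatorname{avg}a_i)=O(\gamma)\,w_i(c_i^0+\bar\omega_i).$$

In this class, $w_i\le4e^9(y_i^{J+1}-x_i)$. The tangent inequality for $A$ at $x$ gives

$$\gamma\sum_ic_i^0(y_i^{J+1}-x_i)\le A(y^{J+1})-A(x)\le\Gamma.$$

With (10), this class also contributes $O(\gamma\Gamma)$.

*(c) The remaining coordinates.* Here $u_i\le2e^9y_i^j$ for every $j$. Jensen's inequality gives $\bar b_i\le\operatorname{avg}b_i$. Hence $\mathcal T_i\le\operatorname{avg}\tau$, where, suppressing $i$ and $j$,

$$\tau=(b-a)(u-y)-\tfrac\theta2a\,\mathrm{KL}(u\|y).$$

The choice $\alpha=\eta(u-y)/y$ is allowed in the definition of the gain, so

$$g\ge\eta\left[(b-a)(u-y)-K\eta(a+b)(u-y)^2/y\right].$$

There are three cases.

- If $b\le3a$, then (A4) gives $\mathrm{KL}(u\|y)\ge(u-y)^2/(4e^9y)$. Since $4K\eta\le\theta/(8e^9)$, we get $g\ge\eta\tau$.
- If $b>3a$ and $u>y$, then $K\eta(a+b)(u-y)/y\le(b-a)/2$. Hence $g\ge\eta\tau/2$.
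- If $b>3a$ and $u\le y$, then $\tau\le0$.

Since $g\ge0$, we have $\tau\le2g/\eta$ in all three cases. By (7), this class contributes at most $4\xi/\eta$.

Inserting these bounds in (8) gives $f(x)-f^\star\le\xi+4\gamma^6\xi+O(\gamma^5\xi)\le\gamma^7\xi$. ∎

### B.6 Proof of Corollary 6

We claim that $f(x)-f^\star\le2\gamma^7\xi_k$ before stage $k$. For $k=0$, this is Lemma 1. By Lemma 5, the gap after stage $k$ is then at most $\max\{2\gamma^7-1,\gamma^7\}\xi_k=2\gamma^7\xi_{k+1}$. The final gap is therefore at most $2Fe^{-\gamma^2/2}\le F^{-10}$. By (2), every gain at the output is at most $F^{-10}$.

Suppose the unconstrained maximizer in the definition of $g_i$ is allowed. With $t=|a_i-b_i|$, Lemma 1 gives

$$F^{-10}\ge g_i=\frac{x_it^2}{4K(a_i+b_i)}\ge\frac{\delta t^2}{4K(2F^2+t)}.$$

Hence $t\le F^{-2}$, and both claims follow from $x_i\le7\nu$. Otherwise, $a_i>b_i$ and $x_i\le2\delta$, so $0<x_i\partial_if\le2\delta F^2\le\nu^{-2}$. ∎

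### B.7 Proof of Theorem 7

The iterations were counted in Section 5.3. Write $\Psi_t=\Psi(x^t)$, with $\Psi_{-1}=\Psi_0=0$. Note that $\Phi_0=p+d\le2\nu$.

**Admissibility.** We argue by induction. All earlier outputs satisfy $P(x^\tau)\preceq7I$, and hence $0\preceq\Psi_\tau\preceq7\lambda I$. If time $t$ is reached, then $\Phi_{t-1}\le\nu^2$. The first argument of $\mathrm{Solve}$ equals

$$\log Y_{t-1}-3\Psi_{t-1}+2\Psi_{t-2}-\gamma I\preceq\log Y_{t-1}.$$

Furthermore, $S_{t-1}\succeq\nu^{-2/q}I\succeq\frac34I$ and $0\le s_i^{t-1}\le\lambda\nu^2$. Thus the triple is admissible.

**If the loop finishes.** From $\Phi_T\le\nu^2$ we get $M_T\preceq(2\log\nu+14\lambda)I\preceq\gamma I$ and $S_T\succeq\frac34I$. Since $M_T=\gamma T(P(\bar x)-I)$ and $S_T=I+\frac T4(C(\bar x)-I)$, the point $\bar x$ is an $\varepsilon$-solution.

**If the loop stops at time $k$.** Let $f_t$ be the potential at time $t$. Then

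$$\partial_if_t(x^t)=\gamma\langle P_i,Y_t\rangle-\gamma\langle C_i,Z_t\rangle+s_i^t-s_i^{t-1}+h'(x_i^t)\langle P_i,W_t\rangle.\tag{13}$$

Sum this over $t\le k$. Corollary 6, together with $\operatorname{tr}P_i=1$ and $\varphi'\le\lambda$, gives $\langle P_i,\hat Y\rangle\ge\langle C_i,\hat Z\rangle$.

It remains to compare the traces. Put

$$\Delta_t=\Psi_t-\Psi_{t-1},\qquad N_t=\gamma\theta\sum_i\mathrm{KL}(x_i^t\|x_i^{t-1})P_i.$$

The definitions of $Y_t$ and $s^t$, and the convexity of $S\mapsto\operatorname{tr}S^{-q}$, give

$$\begin{aligned}
\gamma\langle Y_t,P(x^t)-I\rangle&=\operatorname{tr}Y_t-\operatorname{tr}Y_{t-1}+D(Y_t\|Y_{t-1})-\langle Y_t,\Delta_t-2\Delta_{t-1}\rangle,\\
\langle s^t-s^{t-1},x^t\rangle&=\langle s^t,x^t\rangle-\langle s^{t-1},x^{t-1}\rangle-\langle Y_{t-1},\Delta_t-N_t\rangle,\\
\gamma\langle Z_t,I-C(x^t)\rangle&\ge\operatorname{tr}S_t^{-q}-\operatorname{tr}S_{t-1}^{-q}.
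\end{aligned}$$

Multiply (13) by $x_i^t$ and sum over $i$ and $t$. By Corollary 6, the result is at most $kn\nu^{-2}\le1$. Using the three relations above, $yh'(y)\ge h(y)$, and $\langle s^k,x^k\rangle\ge0$, we obtain

$$\gamma\sum_t(\operatorname{tr}Y_t-\operatorname{tr}Z_t)+\sum_t\langle W_t,H(x^t)\rangle+\Phi_k-\Phi_0-2\langle Y_k,\Delta_k\rangle+\Xi\le1.\tag{14}$$

Here, with the convention $Y_{k+1}=Y_k$,

$$\Xi=\sum_{t=1}^k\left[D(Y_t\|Y_{t-1})+\langle Y_{t-1},N_t\rangle+\langle2Y_{t+1}-Y_t-Y_{t-1},\Delta_t\rangle\right].$$

We show that $\Xi\ge0$. First, $\|\Delta_t\|\le7\lambda\le1/20$. Applying (A3) with weights $\max\{x_i^t,x_i^{t-1}\}$, followed by (A4), gives

$$\Delta_t^2\preceq\frac{28\lambda^2}{\gamma\theta}N_t\preceq\frac1{52}N_t.$$

Next, if $U=Y'^{1/2}-Y^{1/2}$, then $Y'-Y=UY^{1/2}+Y^{1/2}U+U^2$. Thus, for Hermitian $\Delta$,

$$|\langle Y'-Y,\Delta\rangle|\le2\|U\|_F\langle Y,\Delta^2\rangle^{1/2}+\|\Delta\|\|U\|_F^2.$$

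Let $u_t=\|Y_t^{1/2}-Y_{t-1}^{1/2}\|_F$ and $v_t=\langle Y_{t-1},\Delta_t^2\rangle^{1/2}$. Apply the last bound with $Y=Y_{t-1}$, once for $Y'=Y_{t+1}$ and once for $Y'=Y_t$:

$$\begin{aligned}
|\langle2Y_{t+1}-Y_t-Y_{t-1},\Delta_t\rangle|&\le(6u_t+4u_{t+1})v_t+\tfrac1{20}(5u_t^2+4u_{t+1}^2)\\
&\le\tfrac12(u_t^2+u_{t+1}^2)+52v_t^2.
\end{aligned}$$

Since $D(Y_t\|Y_{t-1})\ge u_t^2$, $\langle Y_{t-1},N_t\rangle\ge52v_t^2$, and $u_{k+1}=0$, summing gives $\Xi\ge0$.

Finally, $(\gamma+\lambda-y)e^{y-2\gamma}\le e^{-\gamma}$ for all real $y$. Hence $\sum_t\langle W_t,(\gamma+\lambda)I-H(x^t)\rangle\le kpe^{-\gamma}\le1$. Together with (14) and $kp\nu^{-2}\le1$, this gives

$$\operatorname{tr}\hat Y-\operatorname{tr}\hat Z\le3+\Phi_0-(1-15\lambda)\Phi_k\le3+2\nu-\nu^2/2<0.\qquad∎$$

### B.8 Proof of Lemma 9

By (4), $\beta I\preceq C_i\preceq5I$. Since $\Sigma\succeq\beta I$, the width is at most $5/\beta=500m^3$.

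Let $\chi=1$, and let $x$ be uniform on $i_0,\dots,i_L$. Since $v_0=\sum_kw_k$, we have $v_0v_0^\top\preceq m\sum_kw_kw_k^\top$. Thus

$$C(x)\succeq\beta I+\frac1m\sum_kw_kw_k^\top\succeq\Sigma.$$

Let $\chi=0$, and put $z=\sum_kv_k$. Then $|\langle v_k,z\rangle-1|\le1/(20m)$ for every $k$. Hence $\|z\|^2\le2m$, and $\langle w_k,z\rangle^2\le1/(100m^2)$ for $k<L$. It follows that $z^\top C_iz\le0.07/m^2$ for all $i$, whereas $z^\top\Sigma z\ge0.9/m^2$. No $x\ge0$ with $\sum_ix_i\le3/2$ can therefore satisfy $C(x)\succeq\Sigma/2$. ∎

### B.9 Proof of Theorem 8, Part 1

The matrix $\Sigma$ is fixed in advance, so queries to the rescaled instance are equivalent to queries to the $C_i$. Since the $C_i$ will be real, we may replace each queried matrix by its real part. The packing side carries no information. We write $(x^j,Z_j)$ for the $j$-th query.

Let $L=\lfloor d^{1/3}/24\rfloor$, and suppose that the algorithm uses $L$ queries. We need to choose coordinates and directions that past queries cannot see.

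**Lemma 11.** *Let $\mathcal X\subseteq\mathbb R^n$ and $\mathcal Z\subseteq\mathbb S^d$ be subspaces of dimension at most $L$.*

1. *Outside any given set of at most $L$ indices, there is an index $i$ for which some vector $\zeta$ satisfies $\|\zeta\|_\infty\le L/(n-L)$ and $\mathbf e_i-\zeta\perp\mathcal X$.*
2. *Any subspace of $\mathbb R^d$ of codimension at most $d/4$ contains a unit vector $v$ for which some $N\in\mathbb S^d$ satisfies $\|N\|\le8/d$ and $vv^\top-N\perp\mathcal Z$.*

*Proof.* Take an Auerbach basis $(y^j)$ of $\mathcal X$ in the $\ell_1$ norm. Some allowed index satisfies $\sum_j|y_i^j|\le L/(n-L)$. Then $|x_i|\le L\|x\|_1/(n-L)$ on $\mathcal X$. Extending this functional by (A5) gives $\zeta$.

Next, take an Auerbach basis $(B_j)$ of $\mathcal Z$ in the trace norm. Each $B_j$ has at most $d/(4L)$ eigenvalues of modulus above $4L/d$. Let $\mathcal U$ consist of the vectors in the given subspace that are orthogonal to all the corresponding eigenvectors. Its dimension $\ell$ is at least $d/2$. The compression $B_j'$ of $B_j$ to $\mathcal U$ satisfies $\|B_j'\|_F^2\le4L/d$.

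Let $v$ have independent uniform $\pm\ell^{-1/2}$ coordinates in an orthonormal basis of $\mathcal U$. Then $v^\top B_jv$ has mean $\operatorname{tr}B_j'/\ell$ and variance at most $2\|B_j'\|_F^2/\ell^2\le32L/d^3$. Since $L^3\le d$, some realization satisfies

$$\sum_j\left|v^\top B_jv-\operatorname{tr}B_j'/\ell\right|\le L\sqrt{32L/d^3}\le6/d.$$

The coordinates of any $Z\in\mathcal Z$, and the trace of its compression, have modulus at most $\|Z\|_1$. Therefore $|v^\top Zv|\le(1/\ell+6/d)\|Z\|_1\le8\|Z\|_1/d$. Extending this functional by (A5) gives $N$. ∎

Set $i_0=1$, $\zeta^0=0$, and $N_0=0$. After receiving query $k$, the adversary makes two choices.

- It applies part 1 to the span of $x^1,\dots,x^k$, avoiding $i_0,\dots,i_{k-1}$. This gives $i_k$ and $\zeta^k$.
- It applies part 2 to the span of $Z_1,\dots,Z_k$, within the orthogonal complement of $v_0,\dots,v_{k-1}$ and $Z_1v_{k-1},\dots,Z_kv_{k-1}$. This gives $v_k$ and $N_k$.

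With $w_k$ as in Lemma 9 and $N_{L+1}=0$, define

$$D_k=w_kw_k^\top-N_k-N_{k+1},\qquad C_i=2\beta I+\sum_{k<L+\chi}(\mathbf e_{i_k}-\zeta^k)_i\,D_k.$$

For $j\le k$, the construction gives $\langle\mathbf e_{i_k}-\zeta^k,x^j\rangle=0$ and $\langle D_k,Z_j\rangle=0$. Hence the answer to query $j$ involves only the terms $k<j$. These terms are already determined when the answer is due, and they do not depend on $\chi$. The algorithm thus sees the same transcript on both instances.

The $v_k$ are orthonormal and $\|D_k\|\le3$. Since $m^3\le d/1700$, the left-hand side of (4) is at most

$$\frac{16}d+\frac{3mL}{n-L}\le\frac{17}d\le\beta.$$

By Lemma 9, both instances have width at most $d$. The algorithm must return a vector when $\chi=1$ and report infeasibility when $\chi=0$, a contradiction. ∎

### B.10 Proof of Theorem 8, Part 2

Let $L=\lfloor cd^{1/9}\rfloor$ for a small absolute constant $c$. Keep the conventions on queries from Appendix B.9, and suppose that the algorithm makes $L$ queries on every input.

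Independently draw $v_1,\dots,v_L$ uniformly from $\{\pm d^{-1/2}\}^d$, indices $i_0,\dots,i_L$ uniformly from $\{1,\dots,n\}$, and standard Gaussians $G_1,\dots,G_n\in\mathbb S^d$. Put $D_0=w_0w_0^\top$ and $D_k=w_kw_k^\top-\mathbb E[w_kw_k^\top]$ for $k\ge1$. With $\varsigma=\beta/(6\sqrt d)$, define

$$C_i=2\beta I+\varsigma G_i+\sum_{k<L+\chi:\ i_k=i}D_k.$$

With probability $1-o(1)$, the indices are distinct, all $\|G_i\|\le3\sqrt d$ by (A6), and all $|\langle v_k,v_l\rangle|\le1/(20m^2)$ for $k\ne l$ by Chebyshev's inequality. On this event, the left-hand side of (4) is at most $\beta/2+2/d\le\beta$, so Lemma 9 applies. The probabilities of reporting infeasibility for $\chi=0$ and $\chi=1$ must therefore differ by at least $1/3-o(1)$.

We now bound this difference for each fixed random seed of the algorithm. View the instance as a tensor $\mathcal C\in\mathbb R^n\otimes\mathbb S^d$. Put $\mathcal C_0=2\beta\,\mathbf 1\otimes I$ and $\mathcal D_k=\mathbf e_{i_k}\otimes D_k$. The first $j$ answers are equivalent to the projection of $\mathcal C$ onto

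$$\mathcal O_j=\operatorname{span}(x^1,\dots,x^j)\otimes\mathbb S^d+\mathbb R^n\otimes\operatorname{span}(Z_1,\dots,Z_j).$$

Let $\Pi_j$ project onto the orthogonal complement of $\mathcal O_{j-1}$ in $\mathcal O_j$. Condition on the vectors $v_k$, the indices $i_k$, and the earlier answers. Then $\Pi_j\mathcal C$ is Gaussian, with covariance $\varsigma^2\Pi_j$ and mean $\Pi_j(\mathcal C_0+\sum_{k<L+\chi}\mathcal D_k)$.

Define a reference experiment by replacing this mean with $\Pi_j(\mathcal C_0+\sum_{k<j}\mathcal D_k)$. This experiment does not depend on $\chi$. In it, $\mathcal O_k$ depends only on Gaussian noise, $v_1,\dots,v_{k-1}$, and $i_0,\dots,i_{k-2}$. So $\mathcal O_k$ is independent of $\mathcal D_k$.

For $k\ge1$ and fixed $Z$, a direct variance calculation gives $\mathbb E\langle D_k,Z\rangle^2\le8\|Z\|_F^2/d^2$. Also $\|D_k\|_F\le5$. Bounding the projections onto the two summands of $\mathcal O_k$, which commute, we get in the reference experiment

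$$\mathbb E\sum_{j\le k}\|\Pi_j\mathcal D_k\|^2\le\frac{25L}n+\frac{8L}{d^2}=\frac{33L}{d^2}.$$

By the chain rule and the Cauchy–Schwarz inequality, the relative entropy of the reference experiment with respect to either true experiment is

$$\frac1{2\varsigma^2}\sum_{j=1}^L\mathbb E\Big\|\Pi_j\sum_{j\le k<L+\chi}\mathcal D_k\Big\|^2\le\frac{33L^3}{2\varsigma^2d^2}=O(L^9/d).$$

For small $c$, Pinsker's inequality places each true experiment within total variation distance $1/20$ of the reference one. The two probabilities of reporting infeasibility then differ by at most $1/10$, a contradiction. ∎

## References

[1] Z. Allen-Zhu, Y. T. Lee, and L. Orecchia. Using optimization to obtain a width-independent, parallel, simpler, and faster positive SDP solver. *SODA*, 2016.

[2] H. Araki. On an inequality of Lieb and Thirring. *Lett. Math. Phys.*, 1990.

[3] R. Bhatia. *Matrix Analysis*. Springer, 1997.

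[4] D. Boob, S. Sawlani, and D. Wang. Faster width-dependent algorithm for mixed packing and covering LPs. *NeurIPS*, 2019.

[5] P. Christiano, J. Kelner, A. Mądry, D. Spielman, and S.-H. Teng. Electrical flows, Laplacian systems, and faster approximation of maximum flow in undirected graphs. *STOC*, 2011.

[6] K. Davidson and S. Szarek. Local operator theory, random matrices and Banach spaces. In *Handbook of the Geometry of Banach Spaces*, vol. 1, 2001.

[7] J. Diakonikolas and G. Kornowski. Nearly-tight oracle complexity of packing and covering linear programs. arXiv:2611.30805, 2026.

[8] K. Elbassioni and K. Makino. Finding sparse solutions for packing and covering semidefinite programs. arXiv:1809.09698, 2018.

[9] A. Ene and A. Vladu. Improved convergence for $\ell_1$ and $\ell_\infty$ regression via iteratively reweighted least squares. *ICML*, 2019.

[10] R. Jain and P. Yao. A parallel approximation algorithm for positive semidefinite programming. *FOCS*, 2011.

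[11] A. Jambulapati, Y. T. Lee, J. Li, S. Padmanabhan, and K. Tian. Positive semidefinite programming: mixed, parallel, and width-independent. *STOC*, 2020. Erratum on the first page of arXiv:2002.04830.

[12] A. Jambulapati, Y. P. Liu, and A. Sidford. Improved iteration complexities for overconstrained $p$-norm regression. *STOC*, 2022.

[13] A. Jambulapati and K. Tian. Revisiting area convexity: faster box-simplex games and spectrahedral generalizations. arXiv:2303.15627, 2023.

[14] G. Kornowski and O. Shamir. The oracle complexity of simplex-based matrix games: linear separability and Nash equilibria. *COLT*, 2025.

[15] M. Luby and N. Nisan. A parallel approximation algorithm for positive linear programming. *STOC*, 1993.

[16] M. Mahoney, S. Rao, D. Wang, and P. Zhang. Approximating the solution to mixed packing and covering LPs in parallel $\tilde O(\epsilon^{-3})$ time. *ICALP*, 2016.

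[17] A. Nemirovski and D. Yudin. *Problem Complexity and Method Efficiency in Optimization*. Wiley, 1983.

[18] M. Ovsiankin. Computation and applications of Euclidean and normed representations of massive data. arXiv:2609.06329, 2026, Section 5.5.2.

[19] R. Peng, K. Tangwongsan, and P. Zhang. Faster and simpler width-independent parallel algorithms for positive semidefinite programming. arXiv:1201.5135.

[20] J. Sherman. Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow. *STOC*, 2017.

[21] S. Silvey, D. Titterington, and B. Torsney. An algorithm for optimal designs on a finite design space. *Commun. Stat. Theory Methods*, 1978.

[22] M. Simchowitz, A. El Alaoui, and B. Recht. Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. *STOC*, 2018.

[23] C.-E. Tsai, H.-C. Cheng, and Y.-H. Li. Fast minimization of expected logarithmic loss via stochastic dual averaging. arXiv:2311.02557, 2023.

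[24] C.-E. Tsai, Y.-T. Lin, and Y.-H. Li. Data-dependent bounds for online portfolio selection without Lipschitzness and smoothness. *NeurIPS*, 2023.

[25] P. Tseng and D. Bertsekas. On the convergence of the exponential multiplier method for convex programming. *Math. Program.*, 1993.

[26] N. Young. Sequential and parallel algorithms for mixed packing and covering. *FOCS*, 2001.
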